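\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newdefinition{defn}[thm]{Definition}
\newdefinition{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\BarC}{\mathrm{Bar}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\begin{frontmatter}
\title{Mixed tensors and the normality of enhanced and exotic nilpotent
  orbit closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $k$ be an algebraically closed field and $V$ a finite dimensional
  vector space over $k$. The group $\GL(V)$ has finitely many orbits on
  the enhanced nilpotent cone, which consists of the pairs $(v,x)$ of a
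  vector and a nilpotent endomorphism. Achar, Henderson and Jones
  conjectured that the closures of these orbits are normal, and that
  certain quiver varieties lying over them are normal complete
  intersections. We prove both conjectures in arbitrary characteristic.
  We also show that the orbit closures are Cohen--Macaulay, that they
  have rational resolutions, and that their ideals have good
  filtrations. The proof for the orbit closures rests on a bound for the
  power of the determinant which turns their syzygies into polynomial
  modules. In characteristic zero, a symplectic counterpart of this
  bound shows that every orbit closure in Kato's exotic nilpotent cone
  is normal and Gorenstein.
\end{abstract}
\end{frontmatter}

\section*{Introduction}

The singularities of nilpotent orbit closures carry a great deal of
information about representations of reductive groups and their Weyl
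groups. The basic result for the general linear group is the theorem of
Kraft and Procesi (\cite{kraftprocesi}): in characteristic zero the
closure of a conjugacy class of matrices is normal and Cohen--Macaulay
with rational singularities. Donkin \cite{donkin} proved normality in
every characteristic by means of good filtrations, and Mehta and van der
Kallen \cite{mehtavdk} treated the same varieties by Frobenius
splitting.

Two variants of the nilpotent cone are obtained by adding a vector. The
\emph{enhanced nilpotent cone} is the variety of pairs $(v,x)$ with
$v\in V$ and $x$ a nilpotent endomorphism of $V$. Its $\GL(V)$-orbits
were classified by Achar and Henderson \cite{acharhenderson} and by
Travkin \cite{travkin}, and it is the local model for the mirabolic
affine Grassmannian (\cite{fgt}). The \emph{exotic nilpotent cone} is its
symplectic analogue, introduced by Kato \cite{kato} in his study of
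affine Hecke algebras of type $C$. In both cases the orbits are indexed
by bipartitions.

Achar, Henderson and Jones \cite{ahj} conjectured that all enhanced
orbit closures are normal. Working over $\mathbb C$, they wrote each of
them as a quotient of an \emph{enhanced quiver variety}, made the
stronger conjecture that this variety is a normal complete intersection,
and proved it in special cases. To our knowledge both conjectures have
remained open. For the exotic cone, normality is known for the cone
itself (\cite{kato}) and for the orbits with $v=0$ (\cite{ohta}).

In this paper we prove the two conjectures over an algebraically closed
field of any characteristic (Theorems~\ref{thm:enhanced}
and~\ref{thm:quiver}). For the orbit closures we obtain more than was
conjectured, namely a rational resolution and hence the Cohen--Macaulay
property. We also prove that in characteristic zero all exotic orbit
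closures are normal and Gorenstein (Theorem~\ref{thm:exotic}).

The proof of the first result has a parallel in the proof of Schur--Weyl
duality for mixed tensor space by Dipper, Doty and Stoll \cite{dds}. They
have to show that a restriction map is surjective over an arbitrary ring.
Since $V^*\otimes\det\cong\bigwedge^{n-1}V$ for $n=\dim V$, a mixed tensor
space becomes a polynomial module after a twist by a known power of the
determinant. On the polynomial side, bideterminants give control which
does not depend on the ring. Normality is also the surjectivity of a
restriction map, and our weight bounds can be phrased in terms of a twist
by the determinant.

Here is an outline. Each enhanced orbit closure $Y$ is the image of a
vector bundle $Z$ over a flag variety (Section~\ref{sec:bundle}). We have
to show that every regular function on $Z$ comes from the ambient affine
space. The Koszul complex of $Z$ produces modules whose weights have both
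positive and negative entries. In Section~\ref{sec:twist} we show that
these modules and their duals become polynomial after a twist by
$\det^c$, where $c$ is the length of the longest column of the
bipartition. We also show that for such modules the cohomology of a
Grassmannian of subspaces of codimension $c$ is computed by invariant
theory. In Section~\ref{sec:induction} this lets us add one column at a
time. The cohomology of $Z$ turns out to be that of a complex which lives
in nonpositive degrees, and both vanishing and surjectivity follow.
Section~\ref{sec:quiver} treats the quiver varieties by an independent
dimension count, and Section~\ref{sec:exotic} deals with the exotic cone.

Several further ingredients have earlier sources. The induction on
columns goes back to \cite{kraftprocesi}, its two enhanced forms to
\cite{ahj}, and its combination with good filtrations to \cite{donkin}.
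The bundle $Z$ is the resolution of \cite{acharhenderson} with the steps
of the flag reordered. The use of its Koszul complex is the geometric
technique of \cite{weyman}. Lemma~\ref{lem:grassmann} is a characteristic
free instance of the quantization theorems of Teleman \cite{teleman} and
Halpern-Leistner \cite{hl}; see \cite{blv} for related results on
Grassmannians. The stratification in Section~\ref{sec:quiver} follows
Crawley-Boevey's method for moment maps (\cite{cb}).
Section~\ref{sec:exotic} depends on Van den Bergh's theorem on modules of
covariants (\cite{vdb}).

\section{Preliminaries}\label{sec:prelim}

Throughout, $k$ is an algebraically closed field. Its characteristic is
arbitrary except in the statements about the exotic cone. All modules for
algebraic groups are rational. For a vector space $V$ we put
\[
G_V=\GL(V),\qquad X(V)=V\oplus\End(V).
\]

A \emph{bipartition} of $n$ is a pair $(\mu;\nu)$ of partitions with
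$|\mu|+|\nu|=n$. We write $\mu'_j$ for the length of the $j$-th column of
$\mu$. The \emph{columns} of $(\mu;\nu)$ are those of $\mu$ together with
those of $\nu$. There are $t=\mu_1+\nu_1$ of them, and their lengths
$c_1\le\dots\le c_t$ are the column lengths of the partition
$\lambda=\mu+\nu$.

\begin{defn}\label{defn:orbit}
  Let $\dim V=n$. Let $O_{\mu;\nu}\subset X(V)$ be the set of pairs
  $(v,x)$ for which $V$ has a basis
  $\{v_{ij}\mid 1\le j\le\lambda_i\}$ with
  \[
  xv_{ij}=v_{i,j-1},\qquad v=\sum_i v_{i,\mu_i},
  \]
  where $v_{i0}=0$. Let $Y_{\mu;\nu}$ be the closure of $O_{\mu;\nu}$,
  with its reduced structure.
\end{defn}

By \cite[\S2]{acharhenderson} and \cite{travkin}, the $O_{\mu;\nu}$ are
exactly the $G_V$-orbits of pairs $(v,x)$ with $x$ nilpotent, and
\begin{equation}\label{eq:dim}
  \dim O_{\mu;\nu}=n^2-\sum_{i=1}^tc_i^2+|\mu|.
\end{equation}

A \emph{rational resolution} of a variety $Y$ is a proper birational
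morphism $f:Z\to Y$ with $Z$ smooth, $f_*\cO_Z=\cO_Y$, and
$R^if_*\cO_Z=R^if_*\omega_Z=0$ for $i>0$. If there is one, then $Y$ is
normal and Cohen--Macaulay (\cite[\S3.4]{brionkumar}). Our main result is
the following; it will be proved in Section~\ref{sec:induction}.

\begin{thm}\label{thm:enhanced}
  For every bipartition $(\mu;\nu)$ the variety $Y_{\mu;\nu}$ has a
  rational resolution. In particular it is normal and Cohen--Macaulay.
  Its coordinate ring and its ideal in $k[X(V)]$ have good filtrations.
\end{thm}

Now let $\operatorname{char}k=0$ and let $\mathbb V$ be a symplectic
space of dimension $2n$. Let $\mathcal S(\mathbb V)\cong\bigwedge^2\mathbb
V$ be the space of self-adjoint endomorphisms, and put $\mathbb
X(\mathbb V)=\mathbb V\oplus\mathcal S(\mathbb V)$. A decomposition
$\mathbb V=V\oplus V^*$ into Lagrangian subspaces gives an embedding
\[
X(V)\to\mathbb X(\mathbb V),\qquad (v,x)\mapsto(v,x\oplus x^T).
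\]

\begin{defn}
  Let $\mathbb O_{\mu;\nu}$ be the $\Sp(\mathbb V)$-orbit containing
  $O_{\mu;\nu}$, and let $\mathbb Y_{\mu;\nu}$ be its closure, with the
  reduced structure.
\end{defn}

\begin{thm}[\cite{kato,kato2}, {\cite[\S6]{acharhenderson}}]
  \label{thm:exoticorbits}
  The $\mathbb O_{\mu;\nu}$ are distinct, and they are all the orbits of
  pairs $(v,x)\in\mathbb X(\mathbb V)$ with $x$ nilpotent. One has
  $\dim\mathbb O_{\mu;\nu}=2\dim O_{\mu;\nu}$. Moreover $\mathbb
  O_{\rho;\sigma}\subset\mathbb Y_{\mu;\nu}$ if and only if
  $O_{\rho;\sigma}\subset Y_{\mu;\nu}$.
\end{thm}

The next theorem will be proved in Section~\ref{sec:exotic}.

\begin{thm}\label{thm:exotic}
  In characteristic zero, every $\mathbb Y_{\mu;\nu}$ is normal and
  Gorenstein.
\end{thm}

We return to arbitrary characteristic. For a connected reductive group
$G$, let $\nabla(\kappa)$ be the dual Weyl module of highest weight
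$\kappa$. We call a $G$-module $M$ \emph{good} if
$H^i(G,M\otimes\nabla(\kappa))=0$ for all $i>0$ and all dominant
$\kappa$. We only apply this notion to direct sums of finite dimensional
modules, where it means that $M$ has a good filtration
(\cite[II.4.16]{jantzen}). Good modules have no higher cohomology. They
are closed under direct sums, direct summands, extensions and cokernels
of injective maps. Hence a module with a finite left resolution by good
modules is good. We also need the following known facts.

\begin{lem}\label{lem:facts}
  Let $U,V,V'$ be finite dimensional vector spaces and $d=\dim U$.
  \begin{enumerate}
  \item Tensor products of good modules are good, and so are their
    restrictions to Levi subgroups.
  \item A good $G_U\times G_V$-module $M$ is good for $G_U$, and
    $M^{G_U}$ is good for $G_V$.
  \item The ring $k[\Hom(V',V)]$ and its ideal generated by the minors of
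    size $d+1$ are good $G_{V'}\times G_V$-modules.
  \item Composition of maps induces a surjection
    \[
    k[\Hom(V',V)]\to k[\Hom(U,V)\times\Hom(V',U)]^{G_U},
    \]
    whose kernel is the ideal in (3).
  \end{enumerate}
\end{lem}

Part (1) is \cite[II.4.21, II.4.24]{jantzen}. Part (2) follows by
induction on a filtration with factors
$\nabla(\kappa)\otimes\nabla(\kappa')$. Parts (3) and (4) come from the
basis of standard bideterminants; see \cite{dep} and \cite{dp}.

\section{Orbit closures as images of vector bundles}\label{sec:bundle}

Let $(\mu;\nu)$ be a bipartition of $n$ and $V=k^n$. Let
$0=V_0\subset V_1\subset\dots\subset V_t=V$ be the standard flag whose
successive quotients have dimensions
\begin{equation}\label{eq:blocks}
  \mu'_1,\ \mu'_2,\ \dots,\ \mu'_{\mu_1},\
  \nu'_{\nu_1},\ \dots,\ \nu'_2,\ \nu'_1 .
\end{equation}
With this order a longest column sits at one of the two ends. Let
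$P\subset G_V$ be the stabilizer of the flag, $\mathfrak p$ its Lie
algebra, and
$\mathfrak n=\{x\mid xV_j\subset V_{j-1}\text{ for all }j\}$.

\begin{defn}
  Put $W=V_{\mu_1}\oplus\mathfrak n\subset X(V)$ and $Z=G_V\times^PW$.
  Let $f:Z\to X(V)$ be the natural proper map, and let $\xi\subset
  X(V)^*$ be the annihilator of $W$. A one dimensional $P$-module is
  \emph{admissible} if it is one of
  \[
  k,\qquad \det V_{\mu_1}^*,\qquad\det(V/V_{\mu_1}).
  \]
\end{defn}

A $P$-module $\theta$ of dimension one defines a line bundle
$\cO_Z(\theta)$ on $Z$, and
\[
H^i(Z,\cO_Z(\theta))=R^i\ind_P^{G_V}(\theta\otimes k[W]).
\]

\begin{lem}\label{lem:image}
  The image of $f$ is $Y_{\mu;\nu}$, and $\dim Z=\dim Y_{\mu;\nu}$. The
  second and third admissible modules both give the canonical bundle
  $\omega_Z$, up to a character of $G_V$.
\end{lem}

\begin{proof}
  The variety $Z$ is irreducible of dimension $2\dim\mathfrak n+|\mu|$,
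  which is the number in \eqref{eq:dim}. So for the first two claims it
  suffices to show that $O_{\mu;\nu}$ lies in the image. Take a basis as
  in Definition~\ref{defn:orbit}. Give $v_{ij}$ the level $j$ if
  $j\le\mu_i$, and the level $t-\lambda_i+j$ if $j>\mu_i$. The numbers of
  basis vectors of levels $1,\dots,t$ are those in \eqref{eq:blocks}. The
  map $x$ strictly lowers the level, and $v$ is a sum of vectors of level
  at most $\mu_1$. Thus $(v,x)$ is conjugate to an element of $W$.

  The canonical bundle of $G_V/P$ corresponds to $\det\mathfrak n$. So
  $\omega_Z$ corresponds to $\det\mathfrak n\otimes\det W^*=\det
  V_{\mu_1}^*$, and this equals $\det(V/V_{\mu_1})\otimes\det V^*$.
\end{proof}

\section{Twisting by the determinant}\label{sec:twist}

\begin{defn}
  A $G_V$-module is \emph{bounded above by $c$} if all entries of all its
  weights are at most $c$. It is \emph{bounded below by $-c$} if they are
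  all at least $-c$.
\end{defn}

For finite dimensional $M$ these conditions say that $M^*\otimes\det^c$,
respectively $M\otimes\det^c$, is a polynomial module. The model is the
mixed tensor space $V^{\otimes r}\otimes{V^*}^{\otimes s}$, which is
bounded above by $r$ and below by $-s$. The modules in the next lemma
involve a large number of tensor factors of both kinds, but a small twist
is enough for them.

\begin{lem}\label{lem:bound}
  Suppose that all columns of $(\mu;\nu)$ have length at most $c$, and
  let $\theta$ be admissible. Then each module
  $R^i\ind_P^{G_V}(\bigwedge^j\xi\otimes\theta)$ is bounded above by $c$
  and below by $-c$.
\end{lem}

\begin{proof}
  Let $P_0\subset P$ be the group of upper triangular matrices. On
  $P$-modules, derived induction from $P$ agrees with derived induction
  from $P_0$. It therefore suffices to bound $R^i\ind_{P_0}^{G_V}\chi$
  for each weight $\chi=(\chi_1,\dots,\chi_n)$ of
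  $\bigwedge^j\xi\otimes\theta$.

  Let $\chi^+$ be obtained by arranging the numbers $\chi_l+l-1$ in
  decreasing order and then subtracting $(n-1,\dots,1,0)$. By the strong
  linkage principle (\cite[II.6.13]{jantzen}), or by Bott's theorem in
  characteristic zero, every composition factor of
  $R^i\ind_{P_0}^{G_V}\chi$ has highest weight at most $\chi^+$ in the
  dominance order. Hence all entries of all its weights lie between
  \begin{equation}\label{eq:range}
    \chi^+_n=\min_l(\chi_l+l-1)\qquad\text{and}\qquad
    \chi^+_1=\max_l(\chi_l+l-n).
  \end{equation}

  Now $\xi\cong(V/V_{\mu_1})^*\oplus\mathfrak p$. Fix $l$, and suppose
  that it lies in the block $\{p+1,\dots,p+m\}$ of the flag, so that
  $m\le c$. Among the weights of $\mathfrak p$, exactly $n-p-1$ have
  $l$-th entry $1$, exactly $p+m-1$ have $l$-th entry $-1$, and the rest
  have $l$-th entry $0$. Every weight of
  $\bigwedge(V/V_{\mu_1})^*\otimes\theta$ has its entries in
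  $\{-1,0,1\}$. Consequently
  \[
  -(p+m)\le\chi_l\le n-p .
  \]
  Since $p+1\le l\le p+m$, this gives $\chi_l+l-1\ge-m$ and
  $\chi_l+l-n\le m$. The lemma now follows from \eqref{eq:range}.
\end{proof}

Let $\dim U=d$ and $\dim V=d+c$ with $c\ge1$. Put $\mathcal H=\Hom(U,V)$
and let $\mathcal H^\circ$ be the open set of injective maps. Then
$\mathrm{Gr}=\mathcal H^\circ/G_U$ is the Grassmannian of $d$-dimensional
subspaces of $V$, and each $G_U$-module $M$ defines a quasi-coherent
sheaf $\mathcal M$ on it. Restriction from the quotient stack $[\mathcal
H/G_U]$ to its open part $\mathrm{Gr}$ gives maps
\begin{equation}\label{eq:res}
  H^i(G_U,k[\mathcal H]\otimes M)\to H^i(\mathrm{Gr},\mathcal M),
\end{equation}
which are compatible with long exact sequences.

\begin{lem}\label{lem:grassmann}
  If $M$ is bounded above by $c$, then \eqref{eq:res} is an isomorphism
  for all $i$.
\end{lem}

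\begin{proof}
  We may assume that $d\ge1$. Both sides commute with direct limits, so
  it is enough to treat simple modules. The simple module of highest
  weight $\kappa$ embeds in $\nabla(\kappa)$, and the cokernel has
  composition factors of smaller highest weight. These are again bounded
  above by $c$. By induction and the five lemma we are reduced to
  $M=\nabla(\kappa)$ with $\kappa_1\le c$.

  The complement of $\mathcal H^\circ$ has codimension $c+1\ge2$, so
  \eqref{eq:res} is an isomorphism for $i=0$. For $i>0$ the left side
  vanishes, because $k[\mathcal H]\otimes\nabla(\kappa)$ is good by
  Lemma~\ref{lem:facts}.

  For the right side, consider the variety of flags
  $F_1\subset\dots\subset F_d\subset V$ with $\dim F_j=j$. By Kempf's
  vanishing theorem (\cite[II.4.5]{jantzen}) on the fibres over
  $\mathrm{Gr}$, the right side is the cohomology of the line bundle
  \[
  F_1^{\kappa_d}\otimes(F_2/F_1)^{\kappa_{d-1}}\otimes\dots\otimes
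  (F_d/F_{d-1})^{\kappa_1}
  \]
  on this variety. If $\kappa_1\le0$, then
  $(\kappa_d,\dots,\kappa_1,0,\dots,0)$ is antidominant for $G_V$, and
  the higher cohomology vanishes by Kempf's theorem again. Suppose that
  $1\le\kappa_1\le c$. Forgetting $F_d$ defines a $\mathbb P^c$-bundle,
  on whose fibres the line bundle is $\cO(-\kappa_1)$. So in this case
  all cohomology vanishes.
\end{proof}

Replacing $U$ and $V$ by their duals, we get the same statement for the
surjective maps in $\Hom(V,U)$ and modules which are bounded below by
$-c$.

\section{The map $k[X(V)]\to H^0(Z,\cO_Z)$}\label{sec:induction}

Let $(\mu;\nu)$ be a bipartition of $n>0$. Remove a column of maximal
length $c$. We obtain a bipartition $(\bar\mu;\bar\nu)$ of $d=n-c$, and we
say that the step has \emph{type $\mu$} or \emph{type $\nu$} according to
the partition from which the column was taken. Let $U=k^d$. The objects of
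Section~\ref{sec:bundle} attached to $(\bar\mu;\bar\nu)$ are written $\bar
P$, $\bar W$, $\bar\xi$, $\bar Z$, and the standard flag of $U$ is written
$U_\bullet$. Put $Y=Y_{\mu;\nu}$ and $\bar Y=Y_{\bar\mu;\bar\nu}$.

\begin{defn}\label{defn:L}
  Let $L$ be the space of triples $(A,B,u)$ with $A\in\Hom(U,V)$,
  $B\in\Hom(V,U)$ and a vector $u$ as in the table below. The table also
  defines maps $\pi:L\to X(U)$ and $\pi':L\to X(V)$, and an open subset
  $L^\circ$ of $L$.
  \[
  \begin{array}{c|cccc}
    \text{type}&u&\pi&\pi'&L^\circ\\\hline
    \mu&u\in V&(Bu,BA)&(u,AB)&B\text{ surjective}\\
    \nu&u\in U&(u,BA)&(Au,AB)&A\text{ injective}
  \end{array}
  \]
\end{defn}

The group $G_U\times G_V$ acts on $L$, and both maps are equivariant.

\begin{lem}\label{lem:fft}
  The $G_U\times G_V$-module $k[L]$ is good. The map $\pi'$ induces a
  surjection $k[X(V)]\to k[L]^{G_U}$ whose kernel is a good $G_V$-module.
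\end{lem}

\begin{proof}
  This follows from Lemma~\ref{lem:facts}. In type $\nu$ take
  $V'=k\oplus V$. In type $\mu$ take $V'=V$ and tensor with $k[V]$.
\end{proof}

The group $\bar P$ acts freely on $L^\circ$. In type $\nu$, send a triple
to the flag consisting of the spaces $AU_j$ followed by $V$. In type
$\mu$, send it to the flag consisting of $0$ followed by the spaces
$B^{-1}U_j$. By \eqref{eq:blocks}, this makes $L^\circ/\bar P$ a vector
bundle over $G_V/P$ in both cases.

\begin{lem}\label{lem:quotient}
  The map $\pi$ is smooth on $L^\circ$. The map $\pi'$ and the flag just
  described give an isomorphism
  \[
  \bigl(L^\circ\cap\pi^{-1}(\bar W)\bigr)/\bar P\cong Z .
  \]
  Under this isomorphism the trivial $\bar P$-module gives $\cO_Z$. The
  module $\det U_{\bar\mu_1}^*$ in type $\nu$, and the module
  $\det(U/U_{\bar\mu_1})$ in type $\mu$, give $\omega_Z$ up to a
  character of $G_V$.
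\end{lem}

\begin{proof}
  Consider type $\nu$. For fixed injective $A$ the map
  $(B,u)\mapsto(u,BA)$ is linear and surjective, so $\pi$ is smooth on
  $L^\circ$. Moreover $(B,u)\mapsto(Au,AB)$ is a linear isomorphism onto
  the space of pairs $(v,x)$ with $v\in AU$ and $xV\subset AU$. The map
  $A$ identifies $BA$ with the restriction of $x$ to $AU$. So the
  condition $(u,BA)\in\bar W$ says exactly that $(v,x)$ lies in the fibre
  of $Z$ over the flag.

  In type $\mu$, for fixed surjective $B$ the map $(A,u)\mapsto(Bu,BA)$
  is linear and surjective. The map $(A,u)\mapsto(u,AB)$ is a linear
  isomorphism onto the space of pairs $(v,x)$ with $x(\ker B)=0$. The map
  $B$ identifies $BA$ with the endomorphism induced by $x$ on $V/\ker B$,
  and we conclude as before.

  Finally, $A$ identifies $U_{\bar\mu_1}$ with the $\mu_1$-th member of
  the flag in type $\nu$. In type $\mu$, the map $B$ identifies
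  $U/U_{\bar\mu_1}$ with the quotient of $V$ by that member. Now apply
  Lemma~\ref{lem:image}.
\end{proof}

Let $\theta$ be one of the two admissible $\bar P$-modules singled out in
Lemma~\ref{lem:quotient} for the given type, and let $\mathcal L$ be the
resulting line bundle on $Z$. Let
\[
C_\theta=\textstyle\bigwedge^\bullet\bar\xi\otimes\theta\otimes k[L]
\]
be the Koszul complex of the functions $\pi^*\bar\xi$, twisted by
$\theta$ and placed in nonpositive cohomological degrees. It is a complex
of $\bar P\times G_V$-modules.

\begin{lem}\label{lem:koszul}
  Restriction to $L^\circ$ induces isomorphisms of $G_V$-modules
  \[
  \mathbb H^i(\bar P,C_\theta)\cong H^i(Z,\mathcal L)\qquad
  \text{for all }i\in\mathbb Z .
  \]
\end{lem}

\begin{proof}
  By Lemma~\ref{lem:quotient}, the complex of sheaves on $L^\circ/\bar P$
  defined by $C_\theta$ is a resolution of $\mathcal L$. So it suffices to
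  show that restriction from $[L/\bar P]$ to $L^\circ/\bar P$ is an
  isomorphism on the cohomology of each term. Push forward to $[L/G_U]$
  and to $L^\circ/G_U$, respectively, and compare the two Leray spectral
  sequences. It then suffices to show that restriction from $[L/G_U]$ to
  $L^\circ/G_U$ is an isomorphism on the cohomology of $N\otimes k[L]$,
  where
  \[
  N=R^b\ind_{\bar P}^{G_U}\bigl(\textstyle\bigwedge^j\bar\xi
  \otimes\theta\bigr).
  \]
  All columns of $(\bar\mu;\bar\nu)$ have length at most $c$. By
  Lemma~\ref{lem:bound}, the module $N$ is bounded above by $c$ and below
  by $-c$.

  In type $\nu$ we have $k[L]=k[\Hom(U,V)]\otimes N'$, where
  $N'=k[\Hom(V,U)\times U]$ is bounded above by $0$. Hence $N\otimes N'$
  is bounded above by $c$, and Lemma~\ref{lem:grassmann} applies. In type
  $\mu$ we have $k[L]=k[\Hom(V,U)]\otimes N'$, where
  $N'=k[\Hom(U,V)\times V]$ is bounded below by $0$. Here the dual form
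  of Lemma~\ref{lem:grassmann} applies.
\end{proof}

\begin{thm}\label{thm:induction}
  For every bipartition $(\mu;\nu)$ the following hold.
  \begin{enumerate}
  \item For $\mathcal L=\cO_Z$ and $\mathcal L=\omega_Z$ we have
    $H^i(Z,\mathcal L)=0$ for $i>0$, and $H^0(Z,\mathcal L)$ is good.
  \item The map $f^*:k[X(V)]\to H^0(Z,\cO_Z)$ is surjective, and its
    kernel $I$ is good.
  \item If $n>0$, then $\pi'(\pi^{-1}(\bar Y))=Y$.
  \end{enumerate}
\end{thm}

\begin{proof}
  We use induction on $n$, the case $n=0$ being trivial. Put
  $S=k[X(U)]$. Give $k[L]$ its standard grading, and grade $S$ so that
  $\pi^*$ preserves degrees. The generators of $S$ then have degree $1$
  or $2$. Let $S_+$ be the ideal which they generate. For a nonnegatively
  graded $S$-module $M$ let $\BarC(M)$ be the reduced bar complex, with
  terms
  \[
  \BarC_j(M)=M\otimes S_+^{\otimes j}\otimes k[L]\qquad(j\ge0)
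  \]
  in cohomological degree $-j$. In each internal degree it has only
  finitely many nonzero terms. It is exact as a functor of $M$. For
  $M=N\otimes S$ it is homotopy equivalent to $N\otimes k[L]$, by the
  usual contraction, which commutes with all group actions.

  Apply $\BarC$ to the Koszul resolution
  $\bigwedge^\bullet\bar\xi\otimes\theta\otimes S$ of $\theta\otimes
  k[\bar W]$. We obtain quasi-isomorphisms of complexes of $\bar P\times
  G_V$-modules
  \begin{equation}\label{eq:qis}
    C_\theta\longleftarrow
    \mathrm{Tot}\,\BarC\bigl(\textstyle\bigwedge^\bullet\bar\xi\otimes
    \theta\otimes S\bigr)\longrightarrow
    \BarC(\theta\otimes k[\bar W]).
  \end{equation}
  Put $M_\theta=H^0(\bar Z,\cO_{\bar Z}(\theta))$. By
  Lemma~\ref{lem:image} and the induction hypothesis, $M_\theta$ is good
  and $\cO_{\bar Z}(\theta)$ has no higher cohomology. By the tensor
  identity (\cite[I.4.8]{jantzen}), the derived induction of
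  $\BarC_j(\theta\otimes k[\bar W])$ from $\bar P$ to $G_U$ is therefore
  $\BarC_j(M_\theta)$, in degree zero. This is a good $G_U\times
  G_V$-module by Lemmas~\ref{lem:facts} and~\ref{lem:fft}. Thus the terms
  of the right hand complex in \eqref{eq:qis} have no higher $\bar
  P$-cohomology, and their $\bar P$-invariants are
  $\BarC_j(M_\theta)^{G_U}$. Together with Lemma~\ref{lem:koszul} this
  gives
  \begin{equation}\label{eq:main}
    H^i(Z,\mathcal L)\cong H^i\bigl(\BarC(M_\theta)^{G_U}\bigr)
    \qquad\text{for all }i\in\mathbb Z.
  \end{equation}

  The left side of \eqref{eq:main} vanishes for $i<0$, and the right side
  vanishes for $i>0$. So both are concentrated in degree zero. Hence
  $\BarC(M_\theta)^{G_U}$ is a left resolution of $H^0(Z,\mathcal L)$. It
  is finite in each internal degree, and its terms are good $G_V$-modules
  by Lemma~\ref{lem:facts}(2). This proves (1).

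  Now take $\theta=k$. By induction there is an exact sequence of good
  modules $0\to\bar I\to S\to M_k\to0$, where $\bar I$ is the ideal of
  $\bar Y$. Therefore
  \[
  0\to\BarC(\bar I)^{G_U}\to\BarC(S)^{G_U}\to\BarC(M_k)^{G_U}\to0
  \]
  is exact. The middle complex has cohomology $k[L]^{G_U}$, and the right
  one has cohomology $H^0(Z,\cO_Z)$, both in degree zero. It follows that
  $\BarC(\bar I)^{G_U}$ is a left resolution of a module $J$, and that
  there is an exact sequence
  \[
  0\to J\to k[L]^{G_U}\to H^0(Z,\cO_Z)\to0 .
  \]
  The module $J$ is good, for the same reason as in the proof of (1). The
  surjection in this sequence is restriction of functions to
  $L^\circ\cap\pi^{-1}(\bar W)$, because the maps in \eqref{eq:qis} are
  compatible with the obvious maps from $k[L]$ to the three terms of
  degree zero. So $f^*$ is the composite of this surjection with the one
  in Lemma~\ref{lem:fft}. Both have good kernels, and (2) follows.

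  Finally, $J$ is the image of $(\bar I\otimes k[L])^{G_U}$, so its
  elements vanish on $\pi^{-1}(\bar Y)$. By Lemma~\ref{lem:image}, $I$ is
  the ideal of $Y$, and ${\pi'}^*(I)\subset J$. Hence
  $\pi'(\pi^{-1}(\bar Y))\subset Y$. The other inclusion follows from
  Lemmas~\ref{lem:image} and~\ref{lem:quotient}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:enhanced}]
  The variety $Y$ is affine. Theorem~\ref{thm:induction} shows that
  $f_*\cO_Z=\cO_Y$, and that the higher direct images of $\cO_Z$ and
  $\omega_Z$ vanish. Since $\dim Z=\dim Y$, the first equality also
  implies that $f$ is birational. The assertions on good filtrations are
  contained in Theorem~\ref{thm:induction}.
\end{proof}

As with mixed tensor space, the outcome does not depend on the ground
ring.

\begin{cor}
  There is a graded quotient of $\mathbb Z[X(\mathbb Z^n)]$ which is free
  over $\mathbb Z$, and whose base change to each algebraically closed
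  field $k$ is $k[Y_{\mu;\nu}]$. In particular the graded character of
  $k[Y_{\mu;\nu}]$ is independent of $k$.
\end{cor}

\begin{proof}
  The bundle $Z$ is defined over $\mathbb Z$. Each graded component of
  its ring of functions is the module of sections of a vector bundle on a
  flag scheme. By Theorem~\ref{thm:induction} this bundle has no higher
  cohomology on any geometric fibre. So the module of sections is free of
  finite rank and commutes with base change. The map $f^*$ onto it is
  surjective on every fibre, hence surjective.
\end{proof}

\begin{cor}
  Every $\GL(V)$-orbit closure in $V\times\End(V)$ is normal and
  Cohen--Macaulay. The same holds for every orbit closure in $\End(V)$
  under conjugation by the stabilizer $Q$ of a nonzero vector $v$.
\end{cor}

\begin{proof}
  The characteristic polynomial of $x$ is constant on an orbit closure.
  So the projections onto the generalized eigenspaces are fixed
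  polynomials in $x$. They define an equivariant map from the orbit
  closure to $G_V/G'$, where $G'$ is a Levi subgroup. Its fibre is a
  product of translates of varieties $Y_{\mu;\nu}$, which proves the
  first claim. For the second, note that $G_V\times^Q\overline{Q\cdot x}$
  is the open subset of $\overline{G_V\cdot(v,x)}$ on which the vector is
  nonzero.
\end{proof}

\section{$\Lambda_{\mu;\nu}$}\label{sec:quiver}

Number the columns of $(\mu;\nu)$ so that $c_1\le\dots\le c_t$, and so
that the columns of $\mu$ come first among those of equal length. The
index $i$ has \emph{type $\mu$} or \emph{type $\nu$} according to the
origin of the $i$-th column. Put $d_i=c_1+\dots+c_i$. From now on $U_i$
denotes a vector space of dimension $d_i$, so that $U_0=0$ and $U_t=V$.

\begin{defn}[\cite{ahj}]\label{defn:quiver}
  Consider tuples $(A_i,B_i,u_i)_{1\le i\le t}$ with
  $A_i:U_{i-1}\to U_i$, $B_i:U_i\to U_{i-1}$ and $u_i\in U_i$, and put
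  $u_0=0$. The scheme $\Lambda=\Lambda_{\mu;\nu}$ is defined by the
  equations
  \begin{equation}\label{eq:quiver}
    \begin{aligned}
      B_iA_i&=A_{i-1}B_{i-1}&&\text{for }2\le i\le t,\\
      B_iu_i&=u_{i-1}&&\text{for $i$ of type }\mu,\\
      A_iu_{i-1}&=u_i&&\text{for $i$ of type }\nu.
    \end{aligned}
  \end{equation}
\end{defn}

Thus $\Lambda$ is an iterated fibre product of the spaces $L$ of
Definition~\ref{defn:L}. By Theorem~\ref{thm:induction}(3), its image
under $(u_t,A_tB_t)$ is $Y_{\mu;\nu}$.

Call the index $i$ \emph{regular} at a point of $\Lambda$ if one of the
following open conditions holds:
\begin{itemize}
\item $B_i$ is surjective;
\item $i$ has type $\nu$ and $A_i$ is injective;
\item $i$ has type $\mu$ and $(A_i,u_i):U_{i-1}\oplus k\to U_i$ is
  injective.
\end{itemize}

\begin{lem}\label{lem:smooth}
  If all indices are regular at a point, then the equations
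  \eqref{eq:quiver} have independent differentials there.
\end{lem}

\begin{proof}
  The equations with index $i$ involve only variables with index $i-1$ or
  $i$. So it suffices that their derivative with respect to
  $(A_i,B_i,u_i)$ be surjective. Matrix multiplication $(B,A')\mapsto
  BA'$ is a submersion wherever $B$ is surjective or $A'$ is injective.
  In type $\mu$ apply this with $A'=(A_i,u_i)$. In type $\nu$ apply it
  with $A'=A_i$, and use the variable $u_i$ for the remaining equation.
\end{proof}

Put $(a_i,y_i)=(A_i,B_i)$ if $i$ has type $\nu$, and
$(a_i,y_i)=(B_i,A_i)$ if $i$ has type $\mu$. Then $a=(a_i)$ is a
representation of a quiver of type $A$. For fixed $a$, the equations
\eqref{eq:quiver} are linear in $y$ and $u$.

The representation $a$ is a direct sum of interval modules
$[\alpha,\beta]$ with $1\le\alpha\le\beta\le t$. Such a module has one
basis vector at each of the vertices $\alpha,\dots,\beta$, and identity
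maps between them. Let $m_j$ be the multiplicity of $[j,t]$ in $a$. Let
$e_j$ be the number of summands which contain $j$ but not $t$. Then
\[
e_0=e_t=0,\qquad m_j=c_j-(e_j-e_{j-1}).
\]
Let $\Lambda(a)$ be the set of points of $\Lambda$ whose associated
representation is isomorphic to $a$. There are finitely many such sets.
Each is a vector bundle over an orbit of $\prod_{i=1}^t\GL(U_i)$, and so
is irreducible. Let $\delta$ be the number of variables minus the number
of scalar equations in \eqref{eq:quiver}.

\begin{lem}\label{lem:strata}
  We have
  $\dim\Lambda(a)\le\delta-\frac12\sum_{j=1}^t(e_j-e_{j-1})^2$.
\end{lem}

\begin{proof}
  The orbit of $a$ has codimension
  \[
  \dim\End(a)-\sum_jd_j^2+\sum_jd_{j-1}d_j
  =\dim\End(a)-\tfrac12\Bigl(n^2+\sum_jc_j^2\Bigr).
  \]
  The fibre over $a$ exceeds its expected dimension by the dimensions of
  the cokernels of the two linear systems.

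  By the trace pairing, the cokernel of the system for $y$ is dual to the
  space $\End^0(a)$ of endomorphisms of $a$ which vanish on $U_t$. For
  $j\ne j'$, exactly one of the modules $[j,t]$ and $[j',t]$ has a
  homomorphism to the other which is nonzero at the vertex $t$. Hence
  \[
  \dim\End(a)-\dim\End^0(a)=\tfrac12\Bigl(n^2+\sum_jm_j^2\Bigr).
  \]

  The system for $u$ decomposes along the summands of $a$. The summand
  $[\alpha,\beta]$ contributes $1$ to the dimension of the cokernel if
  $\beta<t$, the index $\alpha$ has type $\nu$ and the index $\beta+1$ has
  type $\mu$. Otherwise it contributes nothing. In the first case the
  interval contains some $j$ of type $\nu$ such that $j+1$ has type
  $\mu$, and then $c_{j+1}>c_j$ by our numbering. So the dimension $z$ of
  this cokernel is at most $\sum_{j<t}e_j(c_{j+1}-c_j)$. Altogether,
  \begin{align*}
    \delta-\dim\Lambda(a)&=\tfrac12\sum_j(m_j^2-c_j^2)-z\\
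    &=\tfrac12\sum_j(e_j-e_{j-1})^2+\sum_{j<t}e_j(c_{j+1}-c_j)-z,
  \end{align*}
  and the lemma follows.
\end{proof}

\begin{lem}\label{lem:generic}
  Suppose that $(e_j)$ is zero, or is the characteristic function of an
  interval. Then all indices are regular at a general point of
  $\Lambda(a)$.
\end{lem}

\begin{proof}
  Since $\Lambda(a)$ is irreducible, it is enough to find for each $i$ a
  point at which $i$ is regular. If no summand of $a$ ends at $i-1$, then
  $a_i$ is injective in type $\nu$ and surjective in type $\mu$, and
  there is nothing to prove.

  Suppose that a summand $J$ ends at $i-1$. By hypothesis it is the only
  summand which contains $i-1$ but not $t$, and $m_j\le c_j\le c_i$ for
  $j<i$. Exactly $c_i+1$ summands start at $i$, and at least $c_i$ of
  them are copies of $[i,t]$. Choose $c_i$ of these copies, and call the
  remaining summand $J'$.

  We first write down some solutions of the system for $y$. Give $[j,t]$
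  the \emph{height} $j$ if $j$ has type $\nu$, and $-j$ if $j$ has type
  $\mu$. Let $C=[j,t]$ and $C'=[j',t]$ be summands, with $C$ higher than
  $C'$. Let each $y_l$ send the basis vector of $C$ at its source to the
  basis vector of $C'$ at its target whenever both exist, and let it be
  zero otherwise. This is a solution. Indeed, at a vertex $l<t$ of $C\cap
  C'$, both $A_lB_l$ and $B_{l+1}A_{l+1}$ send the basis vector of $C$ to
  that of $C'$. For $A_lB_l$ with $l=\max(j,j')$ this is precisely the
  condition on the heights. At all other vertices $l<t$ both maps are
  zero. Another solution is given by the map $y_i$ which joins the basis
  vector of $J$ at $i-1$ and that of $J'$ at $i$, all other $y_l$ being
  zero. This works because $J$ and $J'$ are disjoint.

  Number the copies of each $[j,t]$ with $j<i$, and also the chosen
  copies of $[i,t]$. For $1\le r\le c_i$, arrange the copies with number
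  $r$ in a chain of decreasing height. Let $y$ be the sum of the
  solutions belonging to consecutive members of these chains and the
  solution belonging to $J$ and $J'$.

  If $i$ has type $\nu$, then every chain begins with a copy of $[i,t]$.
  So $B_i=y_i$ is surjective, and we may take $u=0$. If $i$ has type
  $\mu$, then every chain ends with a copy of $[i,t]$. So $A_i=y_i$ is
  injective, and its image does not contain the basis vector of the first
  member of any chain. Let $[j,t]$ be the first member of the chain with
  $r=c_i$. Then $j\le i$ and $c_j=c_i$, so $j$ has type $\mu$ by our
  numbering. Hence the basis vectors of this summand form a solution $u$,
  and $u_i$ is not in the image of $A_i$. In both cases $i$ is regular.
\end{proof}

\begin{thm}\label{thm:quiver}
  The scheme $\Lambda_{\mu;\nu}$ is a reduced, irreducible and normal
  complete intersection.
\end{thm}

\begin{proof}
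  Every component of $\Lambda$ has dimension at least $\delta$. By
  Lemma~\ref{lem:strata}, all strata have smaller dimension except the
  one with $(e_j)=0$, which has dimension at most $\delta$. So $\Lambda$
  is an irreducible complete intersection. By the same lemma, a stratum
  of codimension one has $\sum_j(e_j-e_{j-1})^2=2$, which means that
  $(e_j)$ is the characteristic function of an interval.
  Lemmas~\ref{lem:smooth} and~\ref{lem:generic} now show that $\Lambda$
  is smooth in codimension one. Serre's criterion completes the proof.
\end{proof}

\section{A resolution of $k[\mathbb Y_{\mu;\nu}]$}\label{sec:exotic}

In this section $k$ has characteristic zero. We keep the numbering of the
columns, but now $U_i$ is a symplectic space of dimension $2d_i$, with
$U_t=\mathbb V$. For $A_i:U_{i-1}\to U_i$ let $A_i^*$ be the adjoint map.
Put
\begin{gather*}
  K=\prod_{i=1}^{t-1}\Sp(U_i),\qquad
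  \mathcal X=\bigoplus_{i=1}^t\bigl(\Hom(U_{i-1},U_i)\oplus U_i\bigr),\\
  \mathcal T=\bigoplus_{i=1}^{t-1}\mathcal S(U_i)\ \oplus
  \bigoplus_{i\text{ of type }\mu}U_{i-1}\ \oplus
  \bigoplus_{i\text{ of type }\nu}U_i .
\end{gather*}
The equations \eqref{eq:quiver} with $B_i=A_i^*$ are the components of a
$K$-equivariant map $\mathcal X\to\mathcal T$. Let $\Lambda^{\mathrm{ex}}$
be its zero scheme, and put $T=k[\Lambda^{\mathrm{ex}}]^K$. We map
$\Lambda^{\mathrm{ex}}$ to $\mathbb X(\mathbb V)$ by $(u_t,A_tA_t^*)$.
Using \eqref{eq:dim} and Theorem~\ref{thm:exoticorbits} we find
\begin{equation}\label{eq:expected}
  \dim\mathcal X-\dim\mathcal T-\dim K
  =4\sum_id_{i-1}c_i+2|\mu|=\dim\mathbb Y_{\mu;\nu}.
\end{equation}

\begin{lem}\label{lem:lagrangian}
  Let $A:U\to U'$ be a linear map of symplectic spaces with $A^*A$
  nilpotent, and let $u$ be a vector in $U$ or in $U'$. Then there are
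  Lagrangian decompositions $U=E_1\oplus E_2$ and $U'=E_1'\oplus E_2'$,
  respected by $A$ and $A^*$, such that $u$ lies in $E_1$ or $E_1'$.
\end{lem}

\begin{proof}
  Regard the orthogonal sum $N=U\oplus U'$ as a $\mathbb Z/2$-graded
  symplectic space, with form $\omega$. The operator $z=A+A^*$ is odd,
  nilpotent and self-adjoint. Self-adjointness gives $\omega(z^jw,w)=0$
  for all $w$ and $j$, so every cyclic $k[z]$-submodule is isotropic. We
  must write $N$ as the direct sum of two graded isotropic submodules,
  with $u$ in the first. We use induction on $\dim N$.

  Let $r$ be minimal with $z^r=0$. Choose homogeneous $w,w'$ with
  $\omega(z^{r-1}w,w')\ne0$. Then $N_1=k[z]w\oplus k[z]w'$ is
  nondegenerate, and it is free over $k[z]/(z^r)$. The component of $u$
  in $N_1$ has the form $z^jw''$, where $j\ge 0$ and $w''$ is homogeneous
  and not in $zN_1$. Then $N_1$ is the direct sum of $k[z]w''$ and one of
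  $k[z]w$ and $k[z]w'$. This is the required decomposition of $N_1$, and
  the induction hypothesis applies to $N_1^\perp$.
\end{proof}

\begin{lem}\label{lem:support}
  The scheme $\operatorname{Spec}T$ is a closed subscheme of $\mathbb
  X(\mathbb V)$ with support $\mathbb Y_{\mu;\nu}$. It is reduced along
  $\mathbb O_{\mu;\nu}$.
\end{lem}

\begin{proof}
  By the first fundamental theorem for the symplectic group, the
  invariants of $\Sp(U_{i-1})$ on the space of pairs $(A_i,u_{i-1})$ are
  generated by the coordinates of $A_iA_i^*$ and $A_iu_{i-1}$. On the
  space of pairs $(A_i,u_i)$ they are generated by the coordinates of
  $A_iA_i^*$ and $u_i$. Take invariants for
  $\Sp(U_1),\dots,\Sp(U_{t-1})$ in turn. At each stage the equations
  express $(u_{i-1},A_{i-1}A_{i-1}^*)$ in terms of the pair with index
  $i$. Since taking invariants is exact, $k[\mathbb X(\mathbb V)]\to T$
  is surjective. The support of $T$ is the image of
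  $\Lambda^{\mathrm{ex}}$.

  Let $Y_{(i)}$ and $\mathbb Y_{(i)}$ be the orbit closures belonging to
  the first $i$ columns. We claim that $(u_i,A_iA_i^*)\in\mathbb Y_{(i)}$
  at every point of $\Lambda^{\mathrm{ex}}$. Assume this for $i-1$. Apply
  Lemma~\ref{lem:lagrangian} to $A_i$, with $u=u_i$ in type $\mu$ and
  $u=u_{i-1}$ in type $\nu$. The restrictions of $A_i$ and $A_i^*$ to the
  first Lagrangian summands, together with $u$, form a point of the space
  $L$ of Definition~\ref{defn:L}. Its image under $\pi$ lies in
  $Y_{(i-1)}$ by Theorem~\ref{thm:exoticorbits}. Its image under $\pi'$
  therefore lies in $Y_{(i)}$, by Theorem~\ref{thm:induction}(3). This
  proves the claim. Conversely, a point $(A_i,B_i,u_i)$ of
  $\Lambda_{\mu;\nu}$ gives the point $(A_i\oplus B_i^T,u_i)$ of
  $\Lambda^{\mathrm{ex}}$. So the image contains $Y_{\mu;\nu}$. It is
  closed and $\Sp(\mathbb V)$-stable, and hence equals $\mathbb
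  Y_{\mu;\nu}$.

  At a point lying over $(v,x)\in\mathbb O_{\mu;\nu}$, the equations give
  \[
  x^{t-i}=A_t\cdots A_{i+1}A_{i+1}^*\cdots A_t^* ,
  \]
  and this map has rank $2d_i$. So all $A_i$ are injective and all
  $A_i^*$ are surjective. Then $\dot A\mapsto\dot A^*A_i+A_i^*\dot A$ maps
  onto $\mathcal S(U_{i-1})$. The derivative of the $i$-th vector equation
  with respect to $u_i$ is surjective as well. As in
  Lemma~\ref{lem:smooth}, it follows that $\Lambda^{\mathrm{ex}}$ is
  smooth over $\mathbb O_{\mu;\nu}$. This proves the last assertion.
\end{proof}

Lemma~\ref{lem:grassmann} is replaced by the following theorem. A point
is \emph{stable} if it has a closed orbit and a finite stabilizer.

\begin{thm}[\cite{vdb}; see {\cite[\S4.4]{svdb}}]\label{thm:vdb}
  Let $K$ be a connected reductive group, and let $\mathcal X$ be a
  representation which contains a stable point. Let
  $\beta_1,\dots,\beta_N$ be the weights of $\mathcal X^*$, and let
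  $2\rho$ be the sum of the positive roots. Let $M$ be a simple module
  whose highest weight $\chi$ satisfies
  \[
  \chi+2\rho\in\Bigl\{\sum_j a_j\beta_j\Bigm| -1<a_j\le0\Bigr\}.
  \]
  Then $(M^*\otimes k[\mathcal X])^K$ is a maximal Cohen--Macaulay module
  over $k[\mathcal X]^K$, or zero.
\end{thm}

In our situation every $K$-module is self-dual. Moreover, any point of
$\mathcal X$ at which all $A_i$ are injective is stable, by the
Hilbert--Mumford criterion. Indeed, suppose that a one-parameter subgroup
has a limit at such a point and acts trivially on $U_i$. Then $A_i$ kills
the positive weight spaces in $U_{i-1}$, so the subgroup acts trivially on
$U_{i-1}$ as well. Starting with $i=t$, we see that it is trivial.

\begin{lem}\label{lem:mcm}
  For each $j$, the module $C_j=(\bigwedge^j\mathcal T^*\otimes
  k[\mathcal X])^K$ is maximal Cohen--Macaulay over $R=k[\mathcal X]^K$,
  or zero.
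\end{lem}

\begin{proof}
  For a real cocharacter $\gamma$ of a maximal torus of $K$ and a module
  $M$, let $h(M)$ be the sum of the positive values of $\gamma$ on the
  weights of $M$, counted with multiplicity. Let $\chi$ be a weight of
  $\bigwedge^j\mathcal T$. Then $\langle\gamma,\chi+2\rho\rangle\le
  h(\mathcal T)+h(\operatorname{Lie}K)$. The closure of the set in
  Theorem~\ref{thm:vdb} is a polytope with support function $h(\mathcal
  X)$, and the set contains the interior of this polytope. So it suffices
  to prove that
  \begin{equation}\label{eq:ineq}
    h(\mathcal X)-h(\mathcal T)-h(\operatorname{Lie}K)>0\qquad
    \text{for all }\gamma\ne0 .
  \end{equation}

  Let the values of $\gamma$ on $U_i$ be $\pm\gamma_{ia}$, where
  $\gamma_{ia}\ge0$ and $1\le a\le d_i$. For $\tau\ge0$ let $e_i=e_i(\tau)$
  be the number of $a$ with $\gamma_{ia}>\tau$. Note that $e_0=e_t=0$. We
  have $h(U_i)=\int_0^\infty e_i\,d\tau$ and
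  \[
  h(U_i\otimes U_l)=2\sum_{a,b}\max(\gamma_{ia},\gamma_{lb})
  =2\int_0^\infty(e_id_l+e_ld_i-e_ie_l)\,d\tau .
  \]
  Also $\mathcal S(U_i)\oplus\mathfrak{sp}(U_i)\cong U_i\otimes U_i$.
  Hence the left side of \eqref{eq:ineq} is the integral of
  \[
  2\sum_{i=1}^{t-1}e_i(c_{i+1}-c_i)+\sum_{i=1}^t(e_i-e_{i-1})^2
  +\sum_{i\text{ of type }\mu}(e_i-e_{i-1}).
  \]
  This expression is nonnegative, since $m^2+m\ge0$ for every integer
  $m$. It is positive as soon as some $e_i-e_{i-1}$ is positive. For
  $\gamma\ne0$ that happens for all small $\tau$, which proves
  \eqref{eq:ineq}.
\end{proof}

We can now prove the remaining theorem, in a more precise form.

\begin{thm}
  Let $m=\dim\mathcal T$. The $K$-invariant part
  \[
  0\to C_m\to\dots\to C_1\to C_0=R
  \]
  of the Koszul complex of $\Lambda^{\mathrm{ex}}$ is a resolution of
  $k[\mathbb Y_{\mu;\nu}]$. The variety $\mathbb Y_{\mu;\nu}$ is normal
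  and Gorenstein.
\end{thm}

\begin{proof}
  The ring $R$ is Cohen--Macaulay by \cite{hochsterroberts}. It is
  factorial, because $K$ is connected and semisimple, and so it is
  Gorenstein. Since $\mathcal X$ has a stable point, $\dim R=\dim\mathcal
  X-\dim K$.

  The zeroth homology of the complex is $T$, and all its homology modules
  are $T$-modules. By Lemma~\ref{lem:support} and \eqref{eq:expected},
  $\operatorname{Spec}T$ is irreducible of codimension $m$ in
  $\operatorname{Spec}R$. Suppose that the higher homology is nonzero,
  and localize at a minimal prime of its support. This prime has height
  at least $m$, so all terms have depth at least $m$ by
  Lemma~\ref{lem:mcm}. The higher homology now has finite length, and the
  acyclicity lemma of Peskine and Szpiro (\cite{ps}) forces it to vanish.
  This contradiction shows that the complex resolves $T$.

  A resolution of length $m$ by maximal Cohen--Macaulay modules gives
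  $\operatorname{depth}T_{\mathfrak q}\ge\operatorname{ht}\mathfrak
  q-m=\dim T_{\mathfrak q}$ for every prime $\mathfrak q$ of $R$ in the
  support of $T$. So $T$ is Cohen--Macaulay. It is generically reduced by
  Lemma~\ref{lem:support}, hence reduced, and therefore $T=k[\mathbb
  Y_{\mu;\nu}]$. The singular locus of $\mathbb Y_{\mu;\nu}$ lies in the
  complement of the open orbit. By Theorem~\ref{thm:exoticorbits} there
  are finitely many orbits, all of even dimension, so this complement has
  codimension at least two. Thus $T$ is normal.

  Finally, $\mathrm{Ext}^i_R(C_j,R)=0$ for $i>0$. So the canonical module
  $\mathrm{Ext}^m_R(T,R)$ of $T$ is a quotient of $\Hom_R(C_m,R)$. As $K$
  has no nontrivial characters, $C_m\cong R$. The canonical module is
  therefore cyclic, and $T$ is Gorenstein. This proves
  Theorem~\ref{thm:exotic}.
\end{proof}

\begin{rem}
  The results on the exotic cone are weaker than
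  Theorem~\ref{thm:enhanced} in two respects. They are restricted to
  characteristic zero, where Theorem~\ref{thm:vdb} is available, and they
  do not decide whether $\mathbb Y_{\mu;\nu}$ has rational singularities.
\end{rem}

\end{document}
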